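\documentclass[10pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bp}{\bm{p}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\bet}{\bm{\eta}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\title{Pole cancellation for Abelian functions\\ and the Schottky problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that Jacobians can be recognised by the cancellation of poles among Kleinian $\wp$-functions. For a curve of genus $g$, a combination of the cofactors of the matrix $[\wp_{ij}]$ has poles of order less than $g$ exactly when its coefficients define a quadric through the canonical curve. Conversely, we prove that an indecomposable principally polarised abelian variety of dimension $g\geq5$ is a Jacobian if and only if such quadrics span a space of dimension at least $\frac12(g-2)(g-3)$ and have no common singular point. This solves the Schottky problem by a test in linear algebra. We also prove that the 4-index $\wp$-functions are quadratic polynomials in the 2-index ones only for hyperelliptic Jacobians, and that a single function like Baker's $\Delta$ forces the variety to be a hyperelliptic Jacobian.
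\end{abstract}

\section{Introduction} \label{SEC_Intro}

In this paper we study the combinations of $\wp$-functions whose poles cancel on some abelian varieties but not on all of them. Our main result is that these cancellations characterise Jacobians. The cofactors of the $g\times g$ matrix $[\wp_{ij}]$ have poles of order at most $g$. Let $\cK$ be the space of quadratic forms for which the corresponding combination of cofactors has poles of order at most $g-1$. We prove in Theorem \ref{thm:schottky} that an indecomposable principally polarised abelian variety of dimension $g\geq5$ is a Jacobian if and only if
\[
\dim\cK\geq\tfrac12(g-2)(g-3)
\]
and the quadrics in $\cK$ have no common singular point. In that case $\cK$ is the space of quadrics through the canonical curve.

Our second result answers questions raised by England in \cite{En11}. While deriving bases of Abelian functions for $(n,s)$-curves, he suggested that two phenomena are confined to hyperelliptic curves. One is the existence of quadratic polynomials in the $\wp_{ij}$ which supply new functions with double poles. The other is the existence of differential equations giving every $\wp_{ijkl}$ as a quadratic polynomial in the $\wp_{ij}$. Theorem \ref{thm:hyp} proves both statements, for all indecomposable principally polarised abelian varieties of dimension $g\geq3$.

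Several solutions of the Schottky problem are known. They include the theorem of Lie and Wirtinger on translation hypersurfaces (see \cite{Li83}), the characterisations by the KP equation \cite{Sh86} and by trisecants \cite{Kr10}, and the $\Gamma_{00}$ theorem recently proved by Grushevsky and Shatsila \cite{GS26}. Each asks for auxiliary vectors, points or curves satisfying non-linear conditions. The criterion here asks for the ranks of two linear systems, and these can be formed from the Taylor series of the theta function at one point of its divisor. It is closer in spirit to the quadrics of Andreotti and Mayer \cite{AM67}, but their condition is also satisfied by varieties which are not Jacobians.

Our starting point is the Gauss map, as in Andreotti's proof of the Torelli theorem \cite{An58}. For a curve, the function $h$ introduced below is an Abel--Radon transform in the sense of \cite{HP99}. To go in the opposite direction we combine Brylinski's theory of the Radon transform \cite{Br86} with a criterion from \cite{GS26}, which rests on a theorem of Schreieder \cite{Sc16}. Theorem \ref{thm:hyp} uses the Hodge ideals of Musta\c{t}\u{a} and Popa \cite{MP19}, and the description of minors of $[\wp_{ij}]$ as cohomology classes from \cite{NS01} and \cite{Na08}. It also depends on two recent theorems of Huang and Jiang \cite{HJ26}. Their work builds on that of Chen \cite{Ch26}, and similar results were obtained independently by Meng and Popa \cite{MeP26}.

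\vspace{3mm}

Section \ref{SEC_Construct} defines the functions and the matrix which governs their leading terms. Section \ref{SEC_Cof} treats the cofactors, first for curves and then in general, and ends with the characterisation of Jacobians. The differential equations are the subject of Section \ref{SEC_DE}. Before starting we recall the two classical facts which these results generalise.

\vspace{3mm}

The Weierstrass function satisfies
\begin{equation} \label{eq:Weier}
\wp''(u)=6\wp(u)^2-\tfrac12g_2 .
\end{equation}
Baker showed in \cite{Ba03} that this equation extends to hyperelliptic curves of every genus, with each $\wp_{ijkl}$ given by a polynomial of degree two in the $\wp_{ij}$. In genus three his equations involve the function
\begin{equation} \label{eq:Delta}
\Delta=\wp_{11}\wp_{33}-\wp_{12}\wp_{23}-\wp_{13}^2+\wp_{13}\wp_{22}.
\end{equation}
For a general theta function this has poles of order three, but for the $(2,7)$-curve they have order two. We may regard $\Delta$ either as a combination of cofactors or as a quadratic polynomial. The first view leads to Theorem \ref{thm:schottky} and the second to Theorem \ref{thm:hyp}.

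\section{Abelian functions and the Gauss map} \label{SEC_Construct}

Throughout, $(A,\Theta)$ is a principally polarised complex abelian variety of dimension $g\geq3$, with $A=\CC^g/\Lambda$ and coordinates $\bu=(u_1,\dots,u_g)$. We assume that it is \emph{indecomposable}, which means that $\Theta$ is irreducible. Let $\sigma(\bu)$ be a theta function with divisor $\Theta$. For the Jacobian of an $(n,s)$-curve we may take the Kleinian $\sigma$-function. Subscripts on $\sigma$ denote derivatives.

\begin{definition}
We write $\Gamma(m)$ for the space of meromorphic functions on $A$ which are regular outside $\Theta$ and have poles of order at most $m$ along it. For $m\geq2$ the \textbf{$\bm{m}$-index $\bm{\wp}$-functions} are
\[
\wp_{i_1\dots i_m}=-\frac{\partial}{\partial u_{i_1}}\cdots\frac{\partial}{\partial u_{i_m}}\log\sigma\ \in\Gamma(m).
\]
\end{definition}

Let $P=[\wp_{ij}]$ and $M=[\sigma_{ij}]$, and let $\nabla\sigma$ be the gradient, written as a column. Then
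\begin{equation} \label{eq:P}
P=\frac{\nabla\sigma\,\nabla\sigma^T}{\sigma^2}-\frac{M}{\sigma}.
\end{equation}
The first term has rank one, so every $k\times k$ minor of $P$ lies in $\Gamma(k+1)$. A different choice of $\sigma$ adds a constant matrix to $P$, and so alters such a minor by an element of $\Gamma(k)$.

Let $V$ be the dual of $\CC^g$, with coordinates $\bxi=(\xi_1,\dots,\xi_g)$, and let $\PP$ be its projectivisation. The dual projective space $\PP^*$ has homogeneous coordinates $\bu$. The \emph{Gauss map}
\[
\gamma:\Theta_{\rm sm}\to\PP,\qquad \bu\mapsto[\nabla\sigma(\bu)]
\]
is dominant and generically finite \cite[Section 4.4]{BL04}. We fix a smooth projective model $X$ of $\Theta$ on which $\gamma$ is a morphism.

By \cite{EL97} the divisor $\Theta$ is normal with rational singularities. Hence $\operatorname{Sing}\Theta$ has codimension at least three in $A$. It also follows that $H^1(X,\cO)=H^1(\Theta,\cO)=H^1(A,\cO)$, and therefore
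\begin{equation} \label{eq:alb}
V\cong H^0(X,\Omega^1),\qquad \bet\mapsto\textstyle\sum_i\eta_i\,du_i .
\end{equation}

Choose a hypersurface in $\PP$ such that $\gamma$ is finite and \'etale over its complement $\PP^\circ$. Let $V^\circ\subset V$ be the cone over $\PP^\circ$, without the origin, and set
\[
\widehat\Theta=\{(\bu,\bxi)\in\Theta_{\rm sm}\times V^\circ\ :\ \bxi=\lambda\nabla\sigma(\bu)\mbox{ for some }\lambda\neq0\}.
\]
This is a connected finite \'etale cover of $V^\circ$, so the $\xi_i$ are local coordinates on it.

\begin{definition}
The \textbf{support function} of $\Theta$ is the multivalued function $h=\sum_i\xi_iu_i$ on $\widehat\Theta$. We define the matrix $H$ by
\[
du_i=\textstyle\sum_jH_{ij}\,d\xi_j .
\]
\end{definition}

The $du_i$ are regular algebraic forms, so the $H_{ij}$ are regular algebraic functions on $\widehat\Theta$.

\begin{lemma} \label{lem:H}
The matrix $H$ is the Hessian of $h$ with respect to $\bxi$, and its kernel is spanned by $\bxi$. Suppose that linear coordinates are chosen so that $\bxi=(0,\dots,0,1)$ at a given point of $\widehat\Theta$, and let $M'$ be the upper left block of $M$ of size $g-1$. Then $M'$ is invertible at that point, and there
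\begin{equation} \label{eq:HM}
H=\left(\begin{array}{cc}(\lambda M')^{-1}&0\\0&0\end{array}\right).
\end{equation}
\end{lemma}

\begin{proof}
On $\widehat\Theta$ we have $\sum\xi_i\,du_i=0$. Hence $\partial h/\partial\xi_i=u_i$, and $H$ is the Hessian of $h$. At the given point $du_g=0$ and $\sigma_i=0$ for $i<g$. Differentiating $\bxi=\lambda\nabla\sigma$ gives
\[
d\xi_i=\lambda\textstyle\sum_{j<g}\sigma_{ij}\,du_j\qquad(i<g).
\]
The $d\xi_i$ are independent, so $M'$ is invertible and (\ref{eq:HM}) follows. This also gives the kernel.
\end{proof}

\section{Cofactor functions and the Schottky problem} \label{SEC_Cof}

We first translate the cancellation of poles into linear differential equations for $h$, and find these equations for curves. We then show that in general they describe quadrics through a single irreducible variety, whose geometry decides whether $A$ is a Jacobian.

\subsection{The cofactor functions}

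\begin{definition}
The \textbf{cofactor functions} $\cC_{ij}\in\Gamma(g)$ are the cofactors of $P$. A quadratic form $q(\bu)=\sum q_{ij}u_iu_j$, with $q_{ij}=q_{ji}$, is a \textbf{cancelling quadric} if
\[
\textstyle\sum_{i,j}q_{ij}\,\cC_{ij}\in\Gamma(g-1).
\]
We denote the vector space of cancelling quadrics by $\cK$.
\end{definition}

The space $\cK$ does not depend on the choice of $\sigma$. We regard its elements as quadrics in $\PP^*$.

\begin{lemma} \label{lem:lead}
A quadratic form $q$ lies in $\cK$ if and only if $\sum q_{ij}H_{ij}=0$ on $\widehat\Theta$, that is, if and only if
\[
q(\partial/\partial\bxi)\,h=0 .
\]
\end{lemma}

\begin{proof}
Each cofactor of $M+t\,\nabla\sigma\nabla\sigma^T$ has degree at most one in $t$. Let $B_{ij}$ be the coefficient of $t$. By (\ref{eq:P}),
\[
\sigma^g\,\cC_{ij}\equiv(-1)^gB_{ij}\pmod{\sigma}.
\]
So $q\in\cK$ exactly when $\sum q_{ij}B_{ij}$ vanishes on $\Theta$. In the coordinates of Lemma \ref{lem:H}, the matrix $B$ is $\sigma_g^2$ times the adjugate of $M'$, bordered by zeros. By (\ref{eq:HM}) this is a non-zero multiple of $H$. Up to a scalar, $B$ and $H$ transform in the same way under linear changes of coordinates, so they are proportional at every point of $\widehat\Theta$.
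\end{proof}

Note that $B$ is a polynomial in the first and second derivatives of $\sigma$. Since $\Theta$ is irreducible, the condition $\sum q_{ij}B_{ij}=0$ may be tested on its germ at any one smooth point.

\subsection{The functions associated with a curve}

We will use Castelnuovo's bound and the classification of varieties of minimal degree (see \cite{Za99} and \cite{EH87}). A variety is \emph{non-degenerate} if it lies in no hyperplane.

\begin{itemize}
\item[(C)] A non-degenerate irreducible projective variety of codimension $c\geq1$ lies on at most $\binom{c+1}{2}$ independent quadrics, with equality exactly when its degree is $c+1$. A curve of this degree is a rational normal curve. A surface of this degree is either smooth or a cone over a rational normal curve.
\end{itemize}

\begin{theorem} \label{thm:curve}
Let $A$ be the Jacobian of a curve $C$ of genus $g\geq3$, with $du_i$ corresponding to the holomorphic differential $\omega_i$. Then $\cK$ is the space of quadrics containing the canonical curve $[\omega_1:\dots:\omega_g]$. Its dimension is $\binom{g-1}{2}$ if $C$ is hyperelliptic and $\binom{g-2}{2}$ otherwise. If $g\geq5$ these quadrics have no common singular point.
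\end{theorem}

\begin{proof}
Identify a general $\bxi\in V$ with the differential $\omega=\sum\xi_i\omega_i$, which has simple zeros. The points of $\widehat\Theta$ over $\bxi$ correspond to the divisors $D$ of degree $g-1$ contained in the divisor of $\omega$ and satisfying $h^0(D)=1$ (see \cite[Chapter VI]{ACGH}). Up to a constant, $u_i=\sum_{p\in D}\int^p\omega_i$.

Near $p\in D$ write $\omega_i=f_i(t)\,dt$ and $\omega=f(t)\,dt$. The zero $p$ of $f=\sum\xi_jf_j$ moves according to $\partial t/\partial\xi_j=-f_j/f'$. Therefore
\begin{equation} \label{eq:res}
\sum q_{ij}H_{ij}=-\sum_{p\in D}r(p),\qquad
r(p)=\operatorname{Res}_p\frac{q(\omega_1,\dots,\omega_g)}{\omega}.
\end{equation}
If $q$ contains the canonical curve then this vanishes, so $q\in\cK$ by Lemma \ref{lem:lead}.

Conversely, suppose that (\ref{eq:res}) vanishes for all $D$. If $C$ is not hyperelliptic, the general position theorem shows that any $g-1$ zeros of $\omega$ may serve as $D$. Exchanging one point shows that the $r(p)$ are all equal, and so they are zero. If $C$ is hyperelliptic then $D$ contains one point from each conjugate pair of zeros. Replacing $p$ by its conjugate changes the sign of $r(p)$, so again $r(p)=0$. Thus $q(\omega_1,\dots,\omega_g)$ vanishes at the zeros of a general $\omega$, and hence identically.

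The dimensions follow from (C) in the hyperelliptic case and from Max Noether's theorem otherwise. Finally, suppose that all the quadrics are singular at one point, and project from it. We obtain a non-degenerate curve in $\PP^{g-2}$ lying on $\dim\cK$ independent quadrics. By (C), the curve $C$ is not hyperelliptic and its image is a rational normal curve of degree $g-2$. Then $C$ covers this image with degree at least three, so $3(g-2)\leq2g-2$ and $g\leq4$.
\end{proof}

For the $(2,7)$-curve the differentials are proportional to $1,x,x^2$. The only quadric is $u_2^2-u_1u_3$, and $\cC_{22}-\cC_{13}$ is Baker's function (\ref{eq:Delta}). For the $(3,5)$-curve studied in \cite{En11} the differentials are proportional to $1,x,y,x^2$, and we find
\[
\cC_{22}-\cC_{14}\in\Gamma(3).
\]
So every curve of genus at least four has analogues of $\Delta$, provided that we allow polynomials of degree $g-1$.

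\subsection{A projective variety attached to the theta divisor}

We return to an arbitrary $(A,\Theta)$. The local system $\gamma_*\CC$ on $\PP^\circ$ has finite monodromy. Fix a decomposition into irreducible local systems,
\[
\gamma_*\CC=U_0\oplus U_1\oplus\dots\oplus U_r,
\]
with $U_0$ constant. The others are non-constant because the cover is connected. The ring of regular functions on $\widehat\Theta$ splits accordingly as $\cU_0\oplus\dots\oplus\cU_r$. Each $\cU_a$ is an irreducible connection on $V^\circ$, and in particular a module over the Weyl algebra $\CC[\bxi,\partial/\partial\bxi]$.

\begin{lemma} \label{lem:one}
All the entries of $H$ lie in a single summand $\cU_a$, and $a\neq0$.
\end{lemma}

\begin{proof}
The projections onto the summands are constant linear combinations of automorphisms of the Galois closure of $\gamma$. They therefore act on rational 1-forms on $X$ and preserve the holomorphic ones. By (\ref{eq:alb}) we obtain a decomposition $V=V_0\oplus\dots\oplus V_r$. Here $V_0=0$, since $\PP$ has no holomorphic 1-forms.

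If $\bet\in V_a$ then the coefficients of the form
\[
\textstyle\sum_i\eta_i\,du_i=\sum_j(H\bet)_j\,d\xi_j
\]
lie in $\cU_a$. As $H$ is symmetric, for $\bet\in V_a$ and $\bet'\in V_b$ with $a\neq b$ we have
\[
\bet^TH\bet'\in\cU_a\cap\cU_b=0 .
\]
So $H$ is block diagonal. The equation $H\bxi=0$ then shows that the component of $\bxi$ in each $V_a$ lies in the kernel of $H$. This kernel is spanned by $\bxi$, so only one $V_a$ is non-zero.
\end{proof}

We write $\cU$ for this summand and $U$ for its local system. Let $\cF$ be the intersection complex of $U$ on $\PP$. It is a non-constant simple perverse sheaf of geometric origin, equal to $U[g-1]$ on $\PP^\circ$. Let $N\subset\cU$ be the minimal extension of the connection to $V$. This is a simple module over the Weyl algebra, and it is contained in every non-zero submodule of $\cU$.

For $\bp\in\PP^*$ let $\Pi_{\bp}\subset\PP$ be the hyperplane $\sum p_i\xi_i=0$. The \emph{Radon transform} of $\cF$ is obtained by pulling back to the incidence variety, shifting by $g-2$ and pushing forward to $\PP^*$. Its stalk at $\bp$ is $R\Gamma(\Pi_{\bp},\cF)[g-2]$. The transform from $\PP^*$ to $\PP$ is defined in the same way. We need the following results of Brylinski \cite{Br86}, in which the splittings come from the decomposition theorem \cite{BBD}. See also \cite{DE03} for the second statement.

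\begin{itemize}
\item[(R1)] The Radon transform of $\cF$ is the direct sum of a non-constant simple perverse sheaf $\widehat\cF$ and shifted constant sheaves. The Radon transform of $\widehat\cF$ is the direct sum of $\cF$ and shifted constant sheaves.
\item[(R2)] The support of the Fourier transform of $N$ is the cone over the support of $\widehat\cF$. In other words, a homogeneous polynomial $f(\bu)$ vanishes on the support of $\widehat\cF$ if and only if $f(\partial/\partial\bxi)$ acts locally nilpotently on $N$.
\end{itemize}

\begin{definition}
The \textbf{Radon support} of $\Theta$ is the support $Z\subset\PP^*$ of $\widehat\cF$.
\end{definition}

\begin{lemma} \label{lem:Z}
The variety $Z$ is irreducible and non-degenerate, and it lies on every cancelling quadric.
\end{lemma}

\begin{proof}
It is irreducible because $\widehat\cF$ is simple. Let $q\in\cK$. The elements of $\cU$ killed by some power of $q(\partial/\partial\bxi)$ form a submodule over the Weyl algebra. By Lemmas \ref{lem:H} and \ref{lem:lead} this submodule contains the entries of $H$. It is therefore non-zero and contains $N$, so $q$ vanishes on $Z$ by (R2).

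Suppose that a non-zero linear form $\sum\eta_iu_i$ vanishes on $Z$. By (R2) the operator $\partial_{\bet}=\sum\eta_i\,\partial/\partial\xi_i$ has a non-zero kernel in $\cU$. This kernel is stable under all the $\partial/\partial\xi_i$. Its span over the regular functions on $V^\circ$ is thus a non-zero subconnection, and so is the whole of $\cU$.

It follows that along a general line $\bxi_0+t\bet$ each branch of $H$ is a rational function of $t$. On the complete curve carrying this branch we have $d\bu=H\bet\,dt$. The left side is holomorphic, while the right side is pulled back from $\PP^1$, so both vanish. Hence $H\bet=0$ on $\widehat\Theta$, contrary to Lemma \ref{lem:H}.
\end{proof}

\subsection{Characterising Jacobians}

The \emph{Gauss divisor} $G_{\bp}$ is the zero set of $\sum p_i\sigma_i$ on $\Theta$. We use the following answer to a question of Smith and Varley \cite[Proposition 11]{GS26}.

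\begin{itemize}
\item[(G)] Let $g\geq4$. If $G_{\bp}$ is reducible for the general point $\bp$ of some non-degenerate irreducible curve in $\PP^*$, then $(A,\Theta)$ is the Jacobian of a smooth curve.
\end{itemize}

\begin{lemma} \label{lem:dim1}
If $g\geq4$ and $Z$ is a curve, then $(A,\Theta)$ is a Jacobian.
\end{lemma}

\begin{proof}
Let $\bp$ be a general point of $Z$. The stalk of $\widehat\cF$ at $\bp$ is non-zero in degree $-1$, so (R1) gives
\[
H^{g-3}(\Pi_{\bp},\cF)\neq0 .
\]
Only finitely many hyperplanes miss $\PP^\circ$. So $\Pi^\circ=\Pi_{\bp}\cap\PP^\circ$ is dense in $\Pi_{\bp}$, and its complement $Y$ has dimension at most $g-3$.

We claim that $H^{g-3}(Y,\cF)=0$. The lowest cohomology sheaf of $\cF$ is in degree $1-g$, and it contributes only in total degrees at most $2(g-3)+1-g=g-5$. For $j>1-g$, let $d$ be the dimension of the support of $\mathcal{H}^j(\cF)|_Y$. Then $d\leq g-3$, and $d+j\leq-1$ because $\cF$ is an intersection complex. This sheaf contributes only in total degrees at most $2d+j\leq g-4$, which proves the claim.

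Consequently
\[
H_c^{2g-4}(\Pi^\circ,U)=H_c^{g-3}(\Pi^\circ,\cF)\neq0 .
\]
Since $\Pi^\circ$ has dimension $g-2$, this group is the space of coinvariants of $U$ on $\Pi^\circ$. The monodromy is finite, so $U$ has a non-zero section there. Together with $U_0$, this gives two independent sections of $\gamma_*\CC$ over $\Pi^\circ$.

Thus the open subset $\gamma^{-1}(\Pi^\circ)$ of $G_{\bp}$ is disconnected, and $G_{\bp}$ is reducible. As $Z$ is non-degenerate, (G) applies.
\end{proof}

The quadrics through a trigonal canonical curve or a plane quintic cut out a surface. We therefore have to rule out the possibility that $Z$ is such a surface. This follows from the Picard--Lefschetz formula.

\begin{lemma} \label{lem:dim2}
If $g\geq4$ then $Z$ is not a smooth surface.
\end{lemma}

\begin{proof}
Suppose that it is. It is not a plane, by Lemma \ref{lem:Z}, so its dual variety $Z^\vee\subset\PP$ is a hypersurface. Choose a Whitney stratification of $Z$ adapted to $\widehat\cF$. On the open stratum $\widehat\cF$ is the shift of a non-zero local system $L$.

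Let $\bxi_0$ be a general point of $Z^\vee$. By biduality it does not lie on the dual variety of any smaller stratum. So the hyperplane defined by $\bxi_0$ is transverse to all strata except at one point $\bp$ of the open stratum, where it cuts $Z$ in an ordinary node.

Take a small disc in $\PP$ transverse to $Z^\vee$ at $\bxi_0$, and restrict the Radon transform of $\widehat\cF$ to it. Vanishing cycles commute with proper direct images, so we may compute them on the family of hyperplane sections of $Z$. The only contribution comes from $\bp$, where the family has the form $xy=t$. The space of vanishing cycles is therefore $L_{\bp}$ tensored with the first cohomology of the Milnor fibre of a node. It is non-zero, and the monodromy acts on it trivially.

Constant sheaves have no vanishing cycles. By (R1), the space just computed is thus the space of vanishing cycles of $\cF$. But on the disc $\cF$ is a shift of $j_*U$, where $j$ is the inclusion of the punctured disc. Its space of vanishing cycles is $U/U^\tau$, where $\tau$ is the local monodromy. Since $\tau$ has finite order, it does not have the eigenvalue $1$ on this quotient. This is a contradiction.
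\end{proof}

We can now prove the main result.

\begin{theorem} \label{thm:schottky}
Let $(A,\Theta)$ be an indecomposable principally polarised abelian variety of dimension $g\geq4$.
\begin{itemize}
\item[(i)] If $\dim\cK>\binom{g-2}{2}$, then $(A,\Theta)$ is the Jacobian of a hyperelliptic curve.
\item[(ii)] If $\dim\cK=\binom{g-2}{2}$ and the quadrics in $\cK$ have no common singular point, then $(A,\Theta)$ is the Jacobian of a non-hyperelliptic curve.
\item[(iii)] If the common zero set of $\cK$ in $\PP^*$ has dimension at most one, then $(A,\Theta)$ is a Jacobian.
\end{itemize}
In particular, for $g\geq5$, the variety $(A,\Theta)$ is a Jacobian if and only if $\dim\cK\geq\binom{g-2}{2}$ and the quadrics in $\cK$ have no common singular point.
\end{theorem}

\begin{proof}
Let $k=\dim Z$. By Lemma \ref{lem:Z} and (C) we have $k\geq1$ and
\begin{equation} \label{eq:bound}
\dim\cK\leq\binom{g-k}{2}.
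\end{equation}
In case (i) this forces $k=1$. In case (iii) we have $k=1$ because $Z$ lies in the common zero set of $\cK$.

In case (ii) the bound gives $k\leq2$. If $k=2$ then equality holds in (\ref{eq:bound}), and $Z$ is a surface of minimal degree. It is not smooth, by Lemma \ref{lem:dim2}, so it is a cone. The Zariski tangent space of a non-degenerate cone at its vertex is the whole ambient tangent space. Every quadric in $\cK$ is then singular at the vertex, contrary to the hypothesis. So again $k=1$.

Lemma \ref{lem:dim1} now shows that $(A,\Theta)$ is a Jacobian in all three cases. Theorem \ref{thm:curve} determines whether the curve is hyperelliptic, and gives the converse for $g\geq5$.
\end{proof}

The theorem can be read as a statement about bases. The cofactor functions span a subspace of $\Gamma(g)/\Gamma(g-1)$ of dimension $\frac12g(g+1)-\dim\cK$. This number is $2g-1$ for hyperelliptic Jacobians. In every other case it is at least $3g-3$, and equality holds for the remaining Jacobians.

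We have not been able to decide whether the condition on singular points can be dropped from (ii). The proof shows that in any exception $\cK$ would be the system of quadrics through a cone over a rational normal curve. For $g=4$ this system does occur for Jacobians, as the $(3,5)$-curve shows, which is why the equivalence is stated for $g\geq5$.

\section{Differential Equations} \label{SEC_DE}

We now consider polynomials of degree two in the $\wp_{ij}$, and the generalisation of equation (\ref{eq:Weier}). This section is independent of Section \ref{SEC_Cof}.

\subsection{Quadratic polynomials with double poles}

\begin{definition}
A \textbf{$\bm{\Delta}$-function} is an element of $\Gamma(2)$ which is a polynomial of degree two in the $\wp_{ij}$, and is not a linear combination of $1$ and the $\wp_{ij}$.
\end{definition}

This notion is independent of the choice of $\sigma$. The last condition is needed because a quadratic form in the $\wp_{ij}$ may vanish identically. For example, the varieties studied in \cite{De88} include some for which $\sigma=s_1t_1+s_2t_2$, with the $s_i$ and the $t_i$ depending on complementary sets of variables. The corresponding off-diagonal block of $P$ then has rank one.

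Put $A^\circ=A\setminus\Theta$. The sheaf of functions with poles along $\Theta$ carries Saito's Hodge filtration $F_k=I_k\otimes\cO((k+1)\Theta)$, where the $I_k$ are the \emph{Hodge ideals}. The pair $(A,\Theta)$ is log canonical, so $F_0=\cO(\Theta)$. We use the following results.

\begin{itemize}
\item[(H1)] The hypercohomology in degree $g$ of the complex
\[
\Omega^{g-1}\otimes F_0\stackrel{d}{\longrightarrow}\Omega^g\otimes F_1,
\]
placed in degrees $g-1$ and $g$, maps isomorphically onto the Hodge subspace $F^{g-1}H^g(A^\circ,\CC)$ (see \cite{Sa90} and \cite{MP19}).
\item[(H2)] The non-zero ideal $I_1$ is trivial outside $\operatorname{Sing}\Theta$, and at singular points where $M$ has rank at least four. The last assertion is \cite[Theorem D]{MP19} combined with the restriction theorem of \cite{MP18}.
\item[(H3)] We have $H^i(A,I_1\otimes\cO(2\Theta)\otimes\alpha)=0$ for all $i>0$ and all $\alpha\in\operatorname{Pic}^0(A)$ \cite[Section 28]{MP19}.
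\item[(H4)] A non-zero proper ideal sheaf with the vanishing property in (H3) defines a reduced subscheme \cite[Theorem 1.3]{HJ26}.
\item[(H5)] If $\operatorname{Sing}\Theta$ has codimension three in $A$, then $(A,\Theta)$ is the Jacobian of a hyperelliptic curve \cite[Theorem 1.1]{HJ26}.
\end{itemize}

For the next two lemmas we take $\sigma$ to be the canonical theta function \cite[Section 3.2]{BL04}. Its quasi-periodicity says that each $\zeta_i=\sigma_i/\sigma$ differs from a $\Lambda$-periodic function by an antilinear function of $\bu$. Hence the class of $d\zeta_i$ on $A^\circ$ is the restriction of a class of type $(0,1)$ on $A$.

Suppose that a $\Delta$-function exists. After subtracting its terms of lower degree, we have a non-zero function
\[
\Delta=R(P,P)\in\Gamma(2),
\]
where $R$ is a symmetric bilinear form on symmetric matrices. By (\ref{eq:P}), the absence of poles of order four means that $R(\bxi\bxi^T,\bxi\bxi^T)=0$ whenever $\bxi$ is a gradient of $\sigma$ on $\Theta$. The Gauss map is dominant, so this holds for all $\bxi$. A quadratic form vanishing on the symmetric matrices of rank one is a combination of $2\times2$ minors. Thus $\Delta$ is a combination of $2\times2$ minors of $P$.

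\begin{lemma} \label{lem:hodge}
There is a singular point of $\Theta$ at which $M$ has rank at most three and the entire function $\sigma^2\Delta$ does not vanish.
\end{lemma}

\begin{proof}
Let $\varphi=\Delta\,du_1\wedge\dots\wedge du_g$. Since $d\zeta_i=-\sum_j\wp_{ij}\,du_j$, the form $\varphi$ is a constant linear combination of forms
\[
d\zeta_i\wedge d\zeta_j\wedge du_{k_1}\wedge\dots\wedge du_{k_{g-2}} .
\]
Its class is therefore $\rho(\beta)$, where $\beta\in H^{g-2,2}(A)$ and $\rho:H^g(A)\to H^g(A^\circ)$ is the restriction map.

Assume that $\Delta$ is a section of $F_1$. Then $\rho(\beta)\in F^{g-1}H^g(A^\circ)$ by (H1). Morphisms of mixed Hodge structures are strict, so $\rho(\beta)=\rho(\beta')$ for some $\beta'\in F^{g-1}H^g(A)$. The kernel of $\rho$ is a Hodge substructure containing $\beta-\beta'$, so it contains the component of type $(g-2,2)$, which is $\beta$. Hence the class of $\varphi$ is zero.

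By (H1) again, $\varphi$ is then the differential of a global section of $\Omega^{g-1}\otimes\cO(\Theta)$. But $\Gamma(1)=\CC$, so every such section has constant coefficients. This gives $\varphi=0$, a contradiction.

So $\sigma^2\Delta$ is not a section of $I_1\otimes\cO(2\Theta)$. In particular $I_1$ is a proper ideal, and it is radical by (H3) and (H4). Hence $\sigma^2\Delta$ is non-zero at some point of the zero set of $I_1$. By (H2) this point has the stated properties.
\end{proof}

\begin{lemma} \label{lem:local}
Let $\sigma^2\Delta$ be non-zero at a singular point of $\Theta$, and let $r$ be the rank of $M$ there. Then $\operatorname{Sing}\Theta$ contains a manifold of codimension $r$ in $A$ through this point.
\end{lemma}

\begin{proof}
Substituting (\ref{eq:P}) into $\Delta=R(P,P)$ gives the identity of entire functions
\begin{equation} \label{eq:pde}
2R(\nabla\sigma\nabla\sigma^T,M)=\sigma w,\qquad w=R(M,M)-\sigma^2\Delta .
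\end{equation}
Choose affine coordinates centred at the point, in which $M_0=M(0)$ is diagonal with $r$ entries equal to $1$ followed by zeros. The quadratic terms of (\ref{eq:pde}) give
\[
2R\big(M_0\bu(M_0\bu)^T,M_0\big)=\tfrac12\,w(0)\,\bu^TM_0\bu .
\]
Summing over the first $r$ coordinate vectors, we find $4R(M_0,M_0)=r\,w(0)$. If $w(0)$ were zero then $R(M_0,M_0)$ would be zero, and so would $(\sigma^2\Delta)(0)$. Hence $w(0)\neq0$.

Near the origin the equations $\sigma_1=\dots=\sigma_r=0$ define a manifold $Y$ of codimension $r$, with coordinates $u_{r+1},\dots,u_g$. Let $f$ be the restriction of $\sigma$ to $Y$. Along $Y$ the vector $\nabla\sigma$ consists of $r$ zeros followed by the derivatives of $f$. By the form of $M_0$, the function $f$ has no terms of degree less than three.

Suppose that $f$ is non-zero, of order $\mu\geq3$. Restricted to $Y$, the right side of (\ref{eq:pde}) has order $\mu$. The left side has order at least $2(\mu-1)>\mu$, which is impossible. So $f=0$, and both $\sigma$ and $\nabla\sigma$ vanish on $Y$.
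\end{proof}

\subsection{Four-index relations}

For $\bv\in\CC^g$ we use the subscript $v$ for differentiation along $\bv$. Baker's $Q$-function in this direction is
\begin{equation} \label{eq:Q}
Q_v=\wp_{vvvv}-6\wp_{vv}^2
=-\frac{\sigma\sigma_{vvvv}-4\sigma_v\sigma_{vvv}+3\sigma_{vv}^2}{\sigma^2}\ \in\Gamma(2).
\end{equation}
Equation (\ref{eq:Weier}) says that in genus one it is constant. The next lemma shows that no relation of such a simple kind survives in all directions once $g\geq3$.

\begin{lemma} \label{lem:Q}
For some $\bv$, the function $Q_v$ is not a linear combination of $1$ and the $\wp_{ij}$.
\end{lemma}

\begin{proof}
Suppose that $Q_v=c(\bv)+\sum c_{ij}(\bv)\wp_{ij}$ for every $\bv$. Multiplying by $\sigma^2$ and restricting to $\Theta$ gives
\[
4\sigma_v\sigma_{vvv}-3\sigma_{vv}^2=\textstyle\sum c_{ij}(\bv)\,\sigma_i\sigma_j .
\]
So at a point $(\bu,\bxi)$ of $\widehat\Theta$, and for all $\bv$ with $\sum\xi_iv_i=0$, we have
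\[
(\lambda\,\bv^TM\bv)^2=-\tfrac13\textstyle\sum c_{ij}(\bv)\,\xi_i\xi_j .
\]
The right side does not involve $\bu$. The quadratic form $\lambda M'$ of Lemma \ref{lem:H} is therefore determined up to sign by $\bxi$, and by (\ref{eq:HM}) so is $H$.

Hence the form
\[
du_1\wedge du_2=\textstyle\sum_{i,j}H_{1i}H_{2j}\,d\xi_i\wedge d\xi_j
\]
is the same on every sheet of $\gamma$. Its trace is a holomorphic 2-form on $\PP$ and so is zero. Thus $du_1\wedge du_2$ vanishes on $\Theta$, which means that $\sigma_3=\dots=\sigma_g=0$ there. As $g\geq3$, this contradicts the dominance of the Gauss map.
\end{proof}

\begin{theorem} \label{thm:hyp}
For an indecomposable principally polarised abelian variety $(A,\Theta)$ of dimension $g\geq3$ the following are equivalent.
\begin{itemize}
\item[(a)] It is the Jacobian of a hyperelliptic curve.
\item[(b)] Every $\wp_{ijkl}$ is a polynomial of degree at most two in the $\wp_{ij}$.
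\item[(c)] There exists a $\Delta$-function.
\end{itemize}
\end{theorem}

\begin{proof}
That (a) implies (b) is Baker's theorem \cite{Ba03}. If (b) holds then by (\ref{eq:Q}) every $Q_v$ is an element of $\Gamma(2)$ and a polynomial of degree at most two in the $\wp_{ij}$. Lemma \ref{lem:Q} shows that one of them is a $\Delta$-function.

If (c) holds then Lemmas \ref{lem:hodge} and \ref{lem:local} show that $\operatorname{Sing}\Theta$ has codimension at most three in $A$. Since $\Theta$ is normal, the codimension is exactly three, and (a) follows from (H5).
\end{proof}

It follows that for every non-hyperelliptic curve a basis of $\Gamma(2)$ must include functions which are not quadratic polynomials in the $\wp_{ij}$, such as the $Q$-functions used in \cite{En11}. That paper also suggests that only hyperelliptic curves allow all the products $\wp_{ijk}\wp_{lmn}$ to be written as cubic polynomials in the $\wp_{ij}$. We have not settled this further question.

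\end{document}
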